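# The lower tail of the KPZ equation with general initial data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the lower-tail large deviations of the KPZ equation for general initial data, jointly at finitely many space-time points and at every depth beyond the fluctuation scale $T^{1/3}$. The rate is the infimum of a local action $\iint\ell(\frac12u_x^2-u_t)$ with an explicit function $\ell$. At depth of order $T$, $\ell$ is given by an integral equation of Lieb–Liniger type. As consequences we obtain the flat and Brownian rate functions, and the lower-tail rate of the KPZ fixed point with general initial data.

## 1. Introduction

### 1.1 Known results

Let $Z$ solve $\partial_tZ=\frac12\partial_x^2Z+Z\xi$, where $\xi$ is space-time white noise. Then $\log Z$ is the Hopf–Cole solution of the KPZ equation. For the narrow wedge $Z(0,\cdot)=\delta_0$ and any $T_0>0$,
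$$-\log \mathbb P\big(\log Z(T,0)+\tfrac T{24}\le -H\big)=(1+o(1))\,T^2\,\Phi_1(H/T)\tag{1.1}$$
as $H/T^{1/3}\to\infty$, uniformly in $T\ge T_0$. Here
$$\Phi_1(s)=\frac1{4\pi^6}\Big[\frac4{15}(1+y)^{5/2}-\frac4{15}-\frac23y-\frac12y^2\Big],\qquad y=2\pi^2s .$$
The function $\Phi_1$ was predicted by Sasorov, Meerson and Prolhac [SMP]. After the bounds of Corwin and Ghosal [CG1], it was established by Tsai [Ts] and by Cafasso and Claeys [CC]. The uniform statement follows from Charlier, Claeys and Ruzza [CCR, Theorem 2.1 and Corollary 2.2], together with [CC] for bounded $T$.

These proofs rest on a determinantal formula special to the narrow wedge. Much less is known for other data.

- Corwin and Ghosal [CG2] proved upper bounds for general data, and asked how the rate function depends on the data.
- Pu [Pu] recently found the sharp constant for flat data at fixed $T$.
- For the KPZ fixed point, Quastel and Rodriguez [QR] recently found the sharp one-point constant for asymptotically parabolic data.
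- Lin and Tsai [LT] treated the different limit in which $T\to0$ first.
- For TASEP, Olla and Tsai [OT] proved space-time bounds at the analogous speed, but the two bounds do not match.

### 1.2 Results

All quantities depend on an index tending to infinity, which we suppress. We assume
$$T\ge T_0>0,\qquad H/T^{1/3}\to\infty,\qquad H/T\to\theta\in\{0,1,\infty\}.$$
The last condition loses nothing, since one may pass to subsequences and multiply $H$ by a constant. Put
$$X=\sqrt{HT},\qquad N=\min\Big(\frac{H^3}{T},\frac{H^{5/2}}{T^{1/2}}\Big),\qquad h(t,x)=\frac{\log Z(Tt,Xx)+Tt/24}{H}.$$

The initial datum is a deterministic measure, rescaled as $\nu(A)=X^{-1}Z(0,XA)$. Let $f:\mathbb R\to[-\infty,\infty)$ be upper semicontinuous, with $f\not\equiv-\infty$. We say that the data have **profile** $f$ if $\nu([x,x+1])\le e^{C_0H(1+|x|)}$ for some constant $C_0$ and all $x$, and
$$\liminf H^{-1}\log\nu(O)\ge\sup_Of,\qquad \limsup H^{-1}\log\nu(A)\le\sup_Af$$
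for all open $O$ and compact $A$.

For example, $Z(0,y)=e^{Hf(y/X)}$ has profile $f$ whenever $f$ is continuous and $f\le C(1+|x|)$. The narrow wedge has the profile equal to $0$ at the origin and $-\infty$ elsewhere.

Fix finitely many points $(t_i,x_i)\in(0,1]\times\mathbb R$ and levels $z_i\in\mathbb R$. For a convex function $g\ge0$ vanishing on $(-\infty,0]$, define
$$Du=\tfrac12u_x^2-u_t,\qquad S_g(u)=\int_0^1\!\!\int_{\mathbb R}g(Du)\,dx\,dt,\qquad I_g(f;z)=\inf S_g(u).$$
The infimum is over **admissible** $u$: locally Lipschitz functions on $[0,1]\times\mathbb R$ with $u(0,\cdot)\ge f$ and $u(t_i,x_i)\le z_i$ for all $i$.

For $B>0$ let $\chi_B$ be the unique solution on $[-B,B]$ of
$$-2\pi\chi''(w)+\int_{-B}^B\mathsf k(w-w')\chi(w')\,dw'=1,\quad\chi(\pm B)=0,\qquad \mathsf k(w)=4\sum_{j\ge1}\operatorname{Re}\frac1{(j+iw)^3}.\tag{1.2}$$
The operator in (1.2) is positive, with Fourier symbol $2\pi k^2/(1-e^{-|k|})$. Define
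$$\ell_0(a)=\frac{4\sqrt6}{5\pi}a_+^{5/2},\qquad \ell_1(a)=\sup_{B>0}\int_{-B}^B\Big(a-\frac{w^2}2\Big)\chi_B(w)\,dw,\qquad \ell_\infty(a)=\frac12a_+^2 .$$

**Theorem 1.** If the initial data have profile $f$, then
$$\lim \frac1N\log\mathbb P\big(h(t_i,x_i)\le z_i\text{ for all }i\big)=-I_{\ell_\theta}(f;z).$$

**Corollary 2.** As $H/T^{1/3}\to\infty$, uniformly in $T\ge T_0$,
$$-\log \mathbb P\big(\log Z(T,0)+\tfrac T{24}\le -H\big)\sim\begin{cases}2\,T^2\Phi_1(H/T)&\text{if }Z(0,\cdot)=1,\\ T^2\Phi_1(H/T)&\text{if }\log Z(0,\cdot)\text{ is a two-sided Brownian motion.}\end{cases}$$

**Corollary 3.** Let $F\not\equiv-\infty$ be upper semicontinuous, with $F(y)\le C(1+|y|)$. Let $\mathfrak h$ be the KPZ fixed point started from $sF(\cdot/\sqrt s)$. Then
$$\lim_{s\to\infty}\frac1{s^3}\log\mathbb P\big(\mathfrak h(t_i,\sqrt s\,y_i)\le sz_i\ \ \forall i\big)=-\frac{4\sqrt3}{5\pi}\inf_U\int_0^1\!\!\int_{\mathbb R}\big(\tfrac14U_y^2-U_t\big)_+^{5/2}dy\,dt .$$
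The infimum is over locally Lipschitz $U$ with $U(0,\cdot)\ge F$ and $U(t_i,y_i)\le z_i$.

To my knowledge the general statements are new in all three regimes. In the crossover regime $\theta=1$ even the flat rate function had not been established. The results are on the logarithmic scale and do not give lower-order terms like those in [CCR].

### 1.3 Method

Sections 2 and 3 prove Theorem 1 along an ultrafilter, for an unknown convex function $\ell$ independent of the data. The main tool is Gaussian log-concavity, which lets us mollify the height function inside a probability.

Sections 4 and 5 show that the narrow wedge rate $\Phi$ determines $\ell$. A convex function defines a Krein string, and we prove that the spectral measures of the strings of $\ell$ and $\Phi'$ differ exactly by a factor $\sqrt\lambda$. The string of $\Phi_1'$ turns out to be the Coulomb problem. Its Gamow factor $k/(1-e^{-k})$ produces (1.2).

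Several ideas have precedents in physics. The action with $\ell_\infty$ and the hodograph method appear in inviscid optimal fluctuation theory [KK, MKV, KMS]. The exponent $5/2$ in $\ell_0$ is the one found by Derrida and Lebowitz [DL] for TASEP on a ring. The reflection in Lemma 4.1 was used at short times by Smith and Meerson [SM]. That the deep Brownian and narrow wedge tails agree was predicted in [KL].

## 2. Polymer estimates

Let $\mathcal Z$ be the Green's function of the stochastic heat equation, and put
$$\mathsf Z(s,x;t,y)=Xe^{T(t-s)/24}\mathcal Z(Ts,Xx;Tt,Xy).$$
Then $e^{Hh(t,y)}=\int\nu(dx)\mathsf Z(0,x;t,y)$. The kernel $\mathsf Z$ is positive and continuous, satisfies the Chapman–Kolmogorov identity, and is independent over disjoint time intervals. Moreover $\mathsf Z(s,x;t,y)$ has the law of $e^{-H(y-x)^2/2(t-s)}\mathsf Z(0,0;t-s,0)$ [AJRS]. Note that $\log X$ and $\log N$ are $o(H)$.

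Let $M_{s,t}$ be the unnormalised line-to-line continuum polymer [AKQ, AJRS]. This is the random measure on paths $\gamma\in C[s,t]$ whose finite-dimensional densities, including both endpoints, are products of kernels $\mathsf Z$. Let $\mathbb W$ be Wiener measure with variance $1/H$ per unit time and a Lebesgue-distributed starting point.

From now on $\xi$ denotes the rescaled white noise. For bounded, compactly supported $\phi$, the Cameron–Martin and Feynman–Kac formulas give
$$\mathbb E\big[M_{s,t}(G)\,e^{\xi(\phi)-\|\phi\|_2^2/2}\big]=e^{T(t-s)/24}\int G(\gamma)\,e^{\sqrt{T/X}\int_s^t\phi(r,\gamma_r)dr}\,\mathbb W(d\gamma).\tag{2.1}$$
This holds first for cylinder functions $G$, and then for all $G\ge0$ because both sides are measures in $G$.

For integrable $G$, (2.1) characterises $M_{s,t}(G)$. Consequently, if $G$ is supported on paths inside a space-time region, then $M_{s,t}(G)$ depends only on the noise in that region. Also, shears preserve white noise, so Girsanov's formula gives, for piecewise constant $p$,
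$$M_{s,t}\big(G(\gamma)e^{H\int p\,d\gamma}\big)\overset d=e^{\frac H2\int p^2}M_{s,t}\big(G(\gamma+\textstyle\int_s^\cdot p)\big).\tag{2.2}$$

A **partition function** means either $M_{s,t}(G)$ with $G\ge0$ integrable, or $e^{Hh(t,y)}$. The latter satisfies (2.1) with a mixture of Brownian bridges in place of $G\,d\mathbb W$.

**Lemma 2.1.** For partition functions $Y_1,\dots,Y_m$, the function $P(z)=\mathbb P(\log Y_i\le z_i\ \forall i)$ is log-concave and satisfies $P(z\wedge z')\ge P(z)P(z')$.

*Proof.* Condition on the integrals $\xi_j$ of the noise over the dyadic squares of side $2^{-q}$ in $[-q,q]^2$. By (2.1), the conditional expectation of $Y_i$ is a positive mixture of functions $\exp\sum_jb_j\xi_j$ with $b_j\ge0$. Its logarithm is therefore convex and increasing in $(\xi_j)$. Prékopa's theorem and Harris's inequality give the two claims for these conditional expectations. Let $q\to\infty$, using martingale convergence and the right-continuity of $P$. ∎

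Besides (1.1), we use one published estimate [CG2, Theorem 1.4]. For flat data there is $c>0$ such that, for all sufficiently large $T$ and $s$,
$$\mathbb P\big(\log Z(T,0)+\tfrac T{24}\ge sT^{1/3}\big)\le e^{-cs^{3/2}}.\tag{2.3}$$

Put $\beta=\min(1,T^{-1/3})$, so that $\beta H\to\infty$. Write $Y\preceq b$ if $\mathbb EY^\beta\le e^{\beta H(b+o(1))}$. This implies $\mathbb P(Y\le e^{H(b+\varepsilon)})\to1$ for every $\varepsilon>0$. Since $\beta\le1$, the map $Y\mapsto\mathbb EY^\beta$ is subadditive.

**Lemma 2.2.** Let $J$ be a unit interval and $q\ge0$. Uniformly in $0<t\le1$,
$$M_{0,t}\big(e^{qH|\gamma_t-\gamma_0|};\ \gamma_0\in J\big)\preceq q^2t/2 .$$
For fixed $t$ and $d>qt$, the contribution of paths with $\sup_r|\gamma_r-\gamma_0|>d$ is $\preceq q^2t/2-c(d-qt)^2/t$, where $c>0$ is absolute.

*Proof.* By time reversal, $\int\mathsf Z(-1,0;t,y)dy$ has the law of a centred flat solution. Its $\beta$-th moment is bounded, by (2.3) for large $T$ and by the first moment for bounded $T$. It dominates
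$$M_{0,t}(\gamma_0\in[0,\varepsilon])\int\mathsf Z(-1,0;0,x)\,\pi(dx),$$
where $\pi$ is a probability measure on $[0,\varepsilon]$ determined by the noise after time $0$.

Given that noise, concavity and (1.1) show that the last integral has $\beta$-th moment at least $e^{-\beta H(\varepsilon^2/2+o(1))}$. Cover $J$ by intervals of length $\varepsilon$ and let $\varepsilon\to0$. This gives $M_{0,t}(\gamma_0\in J)\preceq0$, and (2.2) with $p=\pm q$ gives the first claim.

By (2.2) it suffices to prove the second claim for $q=0$. Put $c_1=1-2^{-1/4}$. If $\sup|\gamma_r-\gamma_0|>d$, then for some $j\ge0$ the increment of $\gamma$ over some dyadic interval of length $t2^{-j}$ exceeds $c_1d2^{-j/4}$ in absolute value. Bound each such event by the exponential Chebyshev inequality and (2.2). The total $\beta$-th moment is at most
$$e^{o(\beta H)}\sum_{j\ge0}2^{j+1}\exp\big(-\beta Hc_1^2d^22^{j/2}/2t\big).\qquad∎$$

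Fix a nonprincipal ultrafilter on the index set. For a sequence of events $A$, let $R(A)\in[0,\infty]$ be the limit of $-N^{-1}\log\mathbb P(A)$ along it. Then $R(A\cup A')=\min(R(A),R(A'))$. It suffices to prove Theorem 1 along every such ultrafilter.

**Lemma 2.3.** Given $\varepsilon,\Lambda>0$, the following holds for every sufficiently small fixed $\eta>0$. Let $\pi,\pi'$ be random probability measures on a common interval of length $10\eta$, jointly independent of the noise in the time interval $[s,s+\eta]$. Then
$$R\Big(\iint\pi(dx)\,\mathsf Z(s,x;s+\eta,y)\,\pi'(dy)\le e^{-\varepsilon H}\Big)\ge\Lambda .$$

*Proof.* Put $b=2\Lambda/\varepsilon$ and $Y=\mathsf Z(0,0;\eta,0)$. Apply (1.1) at time $\eta T$, and use $\Phi_1(s)\ge c\min(s^3,s^{5/2})$. If $\eta$ is small, then for all large indices and all $z\ge\varepsilon/4$,
$$\mathbb P(Y\le e^{-Hz})\le\exp\big(-c'N\eta^{-1/2}\min(z^3,z^{5/2})\big)\le e^{-2bNz}.$$
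Hence $\mathbb EY^{-bN/H}\le2e^{bN\varepsilon/4}$. We may also assume $(10\eta)^2/2\eta\le\varepsilon/4$. By Jensen's inequality, the same negative moment of the double integral is then at most $2e^{bN\varepsilon/2}$. Markov's inequality finishes the proof. ∎

## 3. The rate is a local action

Let $\mathcal G$ be the set of finite convex functions $g\ge0$ vanishing on $(-\infty,0]$. Let $\mathcal E$ be the event in Theorem 1.

**Proposition 3.1.** There is $\ell\in\mathcal G$, depending only on the sequence $(T,H)$ and the ultrafilter, such that $R(\mathcal E)=I_\ell(f;z)$ for all data, points and levels.

### 3.1 A barrier

We have $f(x)\le C_0(2+|x|)$. Put
$$\psi(t,x)=(C_0+1+t)|x|+\tfrac12(C_0+3)^2t-K_0,$$
with $K_0$ so large that $\psi(t_i,x_i)\le z_i-1$ for all $i$. Then $D\psi\le0$. Choose $K\ge\max_i|z_i|+1$ with $f\le K\vee\psi(0,\cdot)$. Then choose $L$ such that $\psi\ge K$ for $|x|\ge L$.

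If $u$ is admissible, so is $(u\wedge K)\vee\psi$. Its action is no larger, and it equals $\psi$ for $|x|\ge L$. Applying this to $u=K-Ct$ with $C$ large shows that $I_g(f;z)<\infty$ for $g\in\mathcal G$. Since $S_g$ is convex, $I_g(f;\cdot)$ is convex and therefore continuous.

### 3.2 The local cost

A **cell** of slope $p$ is a parallelogram
$$Q=\{(t,x):s\le t\le s+\delta,\ \ y\le x+p(t-s)\le y+\delta^{2/3}\}.$$
Set $M(Q)=M_{s,s+\delta}(e^{-Hp(\gamma_{s+\delta}-\gamma_s)};\ \gamma\text{ stays in }Q)$. By (2.2), the law of $e^{-Hp^2\delta/2}M(Q)$ does not depend on $s,y,p$. We may therefore define $\ell_\delta:\mathbb R\to[0,\infty]$ by
$$R\big(M(Q)\le e^{Hb\delta}\big)=\delta^{5/3}\,\ell_\delta(p^2/2-b).\tag{3.1}$$

The function $\ell_\delta$ is nondecreasing. It is convex by Lemma 2.1, and it vanishes on $(-\infty,0)$ by Lemma 2.2. By Helly's theorem, $\ell_\delta\to\ell$ pointwise along some sequence $\delta\to0$. From now on $\delta$ belongs to this sequence.

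### 3.3 Upper bound on the probability

We claim that
$$R(\mathcal E)\ge I_g(f;z)\quad\text{for every }g\in\mathcal G\text{ with }g\le\ell.\tag{3.2}$$
By monotonicity, $\ell_\delta\ge g-o(1)$ locally uniformly as $\delta\to0$.

We may assume $R(\mathcal E)<\Lambda<\infty$. Fix $\varepsilon\in(0,1)$. We choose, in this order, a small $r$, a small $\delta$, and a small $\eta\le\delta^2$ with $\delta/\eta\in\mathbb N$.

*Step 1: a deterministic function that bounds all passage weights.* Let $\Gamma=(\eta\mathbb Z)^2\cap([r/2,1]\times[-L-2,L+2])$. For $c=(s,x)$ and $c'=(t,y)$ with $s<t$, put $c^-=(s-\eta,x)$ and
$$e^{HU_0(c)}=\int_x^{x+\eta}e^{Hh(s,x')}dx',\qquad e^{HW(c,c')}=\int_x^{x+\eta}\!\!\int_y^{y+\eta}\mathsf Z(s,x';t,y')\,dy'dx' .$$
Outside finitely many events of rate at least $\Lambda$, the following hold on $\Gamma$:

1. $W(c,c')\le U_0(c')-U_0(c^-)+\delta^2$.
2. $U_0(s,x)\ge\sup_{|x'-x|\le r}f(x')-2\varepsilon$ for $r\le s\le3r$.
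3. $U_0(c)\le h(t_i,x_i)+\varepsilon$ when $|c-(t_i-2r,x_i)|_\infty\le r$.

For the first, Chapman–Kolmogorov gives
$$e^{HU_0(c')}\ge e^{HU_0(c^-)}e^{HW(c,c')}\iint\pi(dx')\,\mathsf Z(s-\eta,x';s,x'')\,\pi'(dx'').$$
Here $\pi$ and $\pi'$ are probability measures on $[x,x+\eta]$, determined by the noise before $s-\eta$ and after $s$ respectively. So Lemma 2.3 applies.

For the second, apply Lemma 2.3 on $[0,s]$, with $\pi$ the normalised restriction of $\nu$ to $(x-2r,x+2r)$ and $\pi'$ uniform on $[x,x+\eta]$. For the third, apply it on $[s,t_i]$ with $\pi'=\delta_{x_i}$.

By Lemma 2.2, the event that all $W(c,c')\le\delta^2$ has probability tending to one. By Lemma 2.1, intersecting $\mathcal E$ with it does not change the rate. On this event, inequality 1 remains true when $U_0$ is truncated to $[-K,K]$.

Round the truncated values to a finite $\delta^2$-net of $[-K,K]$. There are finitely many outcomes. Hence there is a deterministic $U:\Gamma\to[-K,K]$ with
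$$R\big(W(c,c')\le U(c')-U(c^-)+3\delta^2\ \text{ for all pairs}\big)\le R(\mathcal E).\tag{3.3}$$
It satisfies 2 and 3 up to an error $\delta^2$, with $f\wedge K$ in place of $f$ and $z_i$ in place of $h(t_i,x_i)$.

*Step 2: mollification.* Extend $U$ to be constant on grid squares and zero elsewhere. Let $u$ be its convolution with a smooth probability density supported in the disc of radius $r/2$. Then $|u|\le K$ and $\|u\|_{C^2}\le C_r$, independently of $\delta$ and $\eta$.

On the grid, $u$ is a convex combination of grid translates of $U$. The law of $W$ is invariant under these translations. By the log-concavity in Lemma 2.1, (3.3) therefore holds with $u$ in place of $U$, for pairs in $[2r,1-2r]\times[-L-1,L+1]$.

*Step 3: independence.* Tile $\Omega=[2r,1-2r]\times[-L,L]$, up to an area tending to zero with $\delta$, by rectangles of duration $\delta$ and width $\delta^{2/3}+2C_r\delta$ starting at grid times. Let $(b,p)=(u_t,u_x)$ at the centre of a rectangle. That rectangle contains a cell $Q$ of slope $p$.

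On the event of Step 2, Taylor's formula gives $M(Q)\le e^{H(b\delta+C_r'\delta^{4/3})}$. The variables $M(Q)$ for different rectangles are independent. So (3.1) gives, for small $\delta$,
$$R(\mathcal E)\ge\sum_Q\delta^{5/3}\ell_\delta\big(p^2/2-b-C'_r\delta^{1/3}\big)\ge\iint_\Omega g(Du)-\varepsilon .$$

*Step 4: the constraints.* Let $t_*=\min t_i$ and $\kappa=1-4r/t_*$. Define $\vartheta(t)=2r+\kappa t$ for $t\le t_*$ and $\vartheta(t)=t-2r$ for $t\ge t_*$. Put $\tilde u(t,x)=\kappa u(\vartheta(t),x)$.

Since $\kappa\le\vartheta'\le1$, we have $D\tilde u\le\kappa\vartheta'Du$, and hence $g(D\tilde u)\le\vartheta'g(Du)$. So the action of $\tilde u$ on $|x|\le L$ is at most $\iint_\Omega g(Du)$.

For small $r$ we have $\tilde u(0,\cdot)\ge f\wedge K-4\varepsilon$ on $[-L,L]$, and $\tilde u(t_i,x_i)\le z_i+3\varepsilon$. Extend $\tilde u\vee\psi$ by $\psi$ for $|x|\ge L$, and add $4\varepsilon$. The result is admissible for the levels $z_i+7\varepsilon$. Thus $R(\mathcal E)\ge I_g(f;z+7\varepsilon)-\varepsilon$, and (3.2) follows.

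### 3.4 The function $\ell$ is finite

Suppose $\ell(a_0)=\infty$, and let $g=(a-a_0)_+^3$. Apply (3.2) to every positive multiple of $g$, for the narrow wedge and the event $h(1,0)\le-s$. This event has finite rate by (1.1), so $I_g=0$ for every $s$.

On the other hand, $-\frac d{dt}u(t,\gamma_t)\le Du+\frac12\dot\gamma^2$ along almost every path $\gamma_t=y\min(t,1-t)$, $|y|\le1$. Averaging over $y$ produces an occupation density in $L^{3/2}$. Hölder's inequality then gives $s\le\frac12+a_0+CS_g(u)^{1/3}$ for every admissible $u$. This is a contradiction for large $s$.

Thus $\ell\in\mathcal G$, the convergence $\ell_\delta\to\ell$ is locally uniform, and $R(\mathcal E)\ge I_\ell(f;z)$.

### 3.5 Lower bound on the probability

Take a nearly optimal function of the form $(u\wedge K)\vee\psi$ for the levels $z_i-4\varepsilon$. Extend it slightly in time, mollify it symmetrically, and add $\varepsilon$. By dominated convergence the action changes arbitrarily little.

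It therefore suffices to prove $R(\mathcal E)\le S_\ell(u)$ for smooth $u$ satisfying
$$|u_x|\le C,\quad u_t\ge|x|-C,\quad u(0,x)\ge f(x)\vee\big((C_0+1)|x|-C\big),\quad u(t_i,x_i)\le z_i-2\varepsilon .$$
The profile assumption then gives $\int e^{-Hu(0,x)}\nu(dx)\le e^{o(H)}$. Constants below do not depend on $\delta$.

Cut $[0,\max t_i]$ into alternating *layers* of duration $\tau=1/(TH)$ and *slabs*, starting with a layer. Arrange that every $t_i$ is the end of a layer and that all endpoints converge. All slabs have duration $\delta$, except for at most one per point $t_i$, whose duration lies in $[\delta/2,2\delta]$.

The mean of $\mathsf Z$ is a heat kernel times $e^{T(t-s)/24}$. So across a layer, uniformly in $x$ and $y$,
$$\mathbb E\,\mathsf Z(s,x;s+\tau,y)\le e^{H(u(s+\tau,y)-u(s,x)+o(1))}.$$
For a slab $[s,t]$ put $Y_{s,t}=M_{s,t}(e^{H(u(s,\gamma_s)-u(t,\gamma_t))})$. Integrating out the noise in the layers gives
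$$\mathbb E\big[e^{Hh(t_i,x_i)}\,\big|\,\text{noise in the slabs}\big]\le e^{H(u(t_i,x_i)+o(1))}\prod_{[s,t]\subset[0,t_i]}Y_{s,t}.\tag{3.4}$$

The exponent in $Y_{s,t}$ is at most $H[(C-|\gamma_s|)(t-s)+C|\gamma_t-\gamma_s|]$. Summing Lemma 2.2 over unit intervals gives three estimates:

- Every slab has $Y_{s,t}\preceq C'\delta$.
- Paths with $|\gamma_s|>L'$ contribute $\preceq0$, for a suitable constant $L'$.
- In a slab of duration $\delta$, paths with $\sup|\gamma_r-\gamma_s|>\delta^{5/6}$ contribute $\preceq0$, if $\delta$ is small.

Consider a slab of duration $\delta$. Take points $y_j\in[-L'-1,L'+1]$ with spacing $\delta^{2/3}-4\delta^{5/6}$. Let $(b_j,p_j)=(u_t,u_x)$, evaluated at $y_j$ and the limiting start time of the slab. Let $Q_j$ be the cell of slope $p_j$ with corner $(s,y_j)$.

Every path not covered by the last two estimates stays in some $Q_j$. If $M(Q_j)\le e^{Hb_j\delta}$, then by Taylor's formula the paths in $Q_j$ contribute at most $e^{C'H\delta^{4/3}}$ to $Y_{s,t}$.

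Intersect all these cell events with the high-probability events supplied by the three estimates. By Lemma 2.1 and (3.1), the intersection has rate at most
$$\sum\delta^{5/3}\ell_\delta(p_j^2/2-b_j)\le S_\ell(u)+o_{\delta\to0}(1).$$
The intersection depends only on the noise in the slabs. On it, each product in (3.4) is at most $e^{C''H\delta^{1/3}}\le e^{\varepsilon H}$. By Markov's inequality, $\mathcal E$ then has conditional probability tending to one. This proves Proposition 3.1. ∎

## 4. The one-point problem for a piecewise linear cost

Let $\Phi_g(s)$ denote $I_g$ for the narrow wedge profile and the single constraint $u(1,0)\le-s$. In this section $g$ may take the value $+\infty$.

**Lemma 4.1.** For the flat profile $f=0$ and the same constraint, $I_g=2\Phi_g(s)$.

*Proof.* The reflection $u\mapsto-u(1-t,x)$ preserves the action. The rescaling $u\mapsto\kappa^{-1}u(\kappa t,\kappa x)$ turns a function on a time interval of length $\kappa$ into one on $[0,1]$, and multiplies its action by $\kappa^{-2}$.

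Average a narrow wedge competitor with its reflection. By convexity this does not increase the action, and the average vanishes at $t=\frac12$. Its second half, rescaled, is a flat competitor with twice its action.

Conversely, given a flat competitor $u$, extend $u\wedge0$ oddly to $[-1,1]$. After rescaling and adding a constant, this is a narrow wedge competitor with at most half the action. ∎

A **polygon** is a function $g$ with nodes $0=a_1<\dots<a_{n+1}$ that vanishes on $(-\infty,0]$, has slope $\rho_j$ on $[a_j,a_{j+1}]$, and equals $+\infty$ beyond $a_{n+1}$. We require $0=\rho_0<\rho_1<\dots<\rho_n$.

Put $m_j=\rho_j-\rho_{j-1}$, and give $\mathbb R^n$ the inner product $\langle w,\bar w\rangle=\sum m_jw_j\bar w_j$. With the convention $w_{n+1}=0$, define
$$(\nabla w)_j=\frac{w_j-w_{j+1}}{a_{j+1}-a_j},\qquad (\mathcal Lw)_j=\frac{\rho_j(\nabla w)_j-\rho_{j-1}(\nabla w)_{j-1}}{m_j}.$$
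The operator $\mathcal L$ is symmetric and positive definite. Let $\sigma_g$ be its spectral measure at the vector $e=(1/m_1,0,\dots,0)$.

**Proposition 4.2.** If $g$ is a polygon, then $\Phi_g'$ agrees on $(0,a_{n+1})$ with a polygon $\tilde g$, and
$$\sigma_g(d\lambda)=\sqrt\lambda\;\sigma_{\tilde g}(d\lambda).$$

*Proof.* Reversing time in Lemma 4.1 gives
$$2\Phi_g(s)=\inf\Big\{\iint g(u_t+\tfrac12u_x^2):\ u(0,0)\le0,\ u(1,\cdot)\ge s\Big\}.\tag{4.1}$$
We construct the minimiser and its Lagrange multiplier.

*Step 1: a linear problem.* The operator $\mathcal M=\nabla\mathcal L\nabla^{-1}$ is
$$(\mathcal M\tau)_j=\frac1{a_{j+1}-a_j}\Big[\frac{\rho_{j-1}}{m_j}(\tau_j-\tau_{j-1})+\frac{\rho_{j+1}}{m_{j+1}}(\tau_j-\tau_{j+1})\Big],$$
where $\tau_{n+1}=0$ and $\rho_{n+1}/m_{n+1}:=1$. So $-\mathcal M$ generates a birth-and-death chain killed at $n+1$.

Hence $-\sqrt{\mathcal M}$ generates this chain run at an independent $\frac12$-stable subordinator. The subordinated chain is stochastically monotone, and all its jump and killing rates are positive.

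Let $\tau^{(k)}_j$ be the probability that the subordinated chain, started at $j$, visits $\{1,\dots,k\}$. Set $\tau^{(0)}=0$. Then $\tau^{(k)}_j$ is nonincreasing in $j$. Also $(\sqrt{\mathcal M}\tau^{(k)})_j$ is positive for $j\le k$ and zero for $j>k$. The numbers $s_k=\sum_j(a_{j+1}-a_j)\tau_j^{(k)}$ satisfy $0=s_0<\dots<s_n=a_{n+1}$.

Write $s\in(0,a_{n+1})$ as $(1-\alpha)s_{k-1}+\alpha s_k$ with $0<\alpha\le1$. For $v\ge0$ set
$$\tau(v)=e^{-v\sqrt{\mathcal M}}\big[(1-\alpha)\tau^{(k-1)}+\alpha\tau^{(k)}\big],\qquad w(v)=\nabla^{-1}\tau(v),\qquad y=-w'(0)=\sqrt{\mathcal L}\,w(0).$$
These have the following properties:

- $1\ge\tau_1\ge\dots\ge\tau_n>0$, and $w_1(0)=s$.
- Each $\tau_j$ decays exponentially and has negative derivative for $v>0$.
- $\tau_j(0)=1$ for $j<k$, and $\tau_j'(0)=0$ for $j>k$.

The equation $w''=\mathcal Lw$ reads
$$m_jw_j''=\rho_j\tau_j-\rho_{j-1}\tau_{j-1}.\tag{4.2}$$
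In particular $w_j''\le\tau_j$.

*Step 2: the minimiser.* For $0<t\le1$ define
$$u(t,x)=\max_{v\ge0}\Big[v|x|-\frac{v^2t}2+\min_{1\le j\le n+1}\big(a_jt+w_j(v)\big)\Big].$$
The index $j$ attains the minimum when $\tau_j(v)\le t\le\tau_{j-1}(v)$, with $\tau_0=1$. Since $w_j''\le\tau_j$, the bracket is strictly concave in $v$. So the maximiser $v(t,x)$ is continuous, vanishes at $x=0$, and equals $u_x$ for $x>0$.

Taking $v=0$ shows that $u\ge0$ and $u(1,\cdot)\ge s$. Also $u(t,0)\le a_{n+1}t$.

Let $v_j(t)$ be the inverse function of $\tau_j$, extended by $0$ for $t\ge\tau_j(0)$. Put $v_0=\infty$ and $v_{n+1}=0$. Up to boundary curves, the region $\{0<t<1,\ x>0\}$ splits into

- *fans*, for $1\le j\le n+1$, where $v_j(t)<v<v_{j-1}(t)$ and $x=vt-w_j'(v)$;
- *plateaus*, for $1\le j\le n$, where $v=v_j(t)$ and $vt-w_{j+1}'(v)<x<vt-w_j'(v)$.

Write $a=u_t+\frac12u_x^2$. On fan $j$ we have $a=a_j$. On plateau $j$, where $v_j(t)>0$, differentiation gives
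$$a=a_j+\frac{x-vt+w_j'(v)}{\tau_j'(v)}\in[a_j,a_{j+1}].$$
A nonempty plateau with $v_j(t)=0$ requires $\tau_j(0)<1$ and $\tau_j'(0)\ne0$. This forces $j=k$, and there $u=a_kt+w_k(0)$ and $a=a_k$.

*Step 3: the multiplier.* For $x\ge0$, with $v=v(t,x)$, put
$$\mu(t,x)=\sum_{i=1}^nm_i\big(vt-w_i'(v)-x\big)_+ .$$
On plateau $j$ and on fan $j+1$, only the terms $i\le j$ contribute. By (4.2), in both regions
$$d\mu=\rho_j(t-\tau_j)\,dv-\rho_j(dx-v\,dt).$$
It follows that $d\mu=-\varrho\,(dx-v\,dt)$, where
$$\varrho=\rho_j\ \text{ on plateau }j,\qquad \varrho=\rho_{j-1}\frac{\tau_{j-1}-w_j''}{t-w_j''}\ \text{ on fan }j .$$
By (4.2), $\varrho\in[\rho_{j-1},\rho_j]$ on fan $j\le n$, and $\varrho\ge\rho_n$ on fan $n+1$. Thus $\varrho\in\partial g(a)$ almost everywhere.

The function $\mu$ is continuous, with locally bounded gradient off finitely many piecewise smooth curves. It is therefore locally Lipschitz for $t>0$. Moreover $\mu(t,0)=\langle1,y\rangle$ is constant. So the even extension of $\varrho$ solves $\varrho_t+(\varrho u_x)_x=0$ weakly, with total mass $2\langle1,y\rangle$.

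The density $\varrho$ vanishes on fan $1$. Since $v_1(t)=O(\log(1/t))$ and $w_1'$ decays, its support shrinks to the origin as $t\to0$. At $t=1$ its support lies in $\{v=0\}$, where $u=s$.

*Step 4: optimality.* Let $\bar u$ be a competitor in (4.1) at any level $\bar s$, and let $\bar a=\bar u_t+\frac12\bar u_x^2$. By convexity,
$$g(\bar a)-g(a)\ge\varrho\,(\bar a-a)\ge\varrho\,(\partial_t+u_x\partial_x)(\bar u-u).$$
Integrate over $t\in[\varepsilon,1]$ using the continuity equation, and let $\varepsilon\to0$. This gives
$$2\Phi_g(\bar s)\ge\iint g(a)+2\langle1,y\rangle(\bar s-s).$$

Conversely, restrict $u-a_{n+1}\varepsilon$ to $t\in[\varepsilon,1]$ and rescale to $[0,1]$. This gives competitors whose levels tend to $s$ and whose actions tend to $\iint g(a)<\infty$. So the convex function $\Phi_g$ is finite and continuous on $(0,a_{n+1})$, and $2\Phi_g(s)=\iint g(a)$. Since $y$ depends continuously on $s$,
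$$\Phi_g'(s)=\langle1,y\rangle .$$

*Step 5: the spectral identity.* Let $y^{(k)}$ be the vector $y$ at $s=s_k$, and let $V_k$ be the space of vectors supported in $\{1,\dots,k\}$. By Step 1, $y^{(k)}\in V_k\setminus V_{k-1}$, and
$$(\mathcal L^{-1/2}y^{(k)})_j=s_k-a_j\quad(j\le k+1),\qquad(\mathcal L^{1/2}y^{(k)})_j=1\quad(j\le k).\tag{4.3}$$

Put $\omega_k=(y^{(k)}-y^{(k-1)})/(s_k-s_{k-1})$ and $\tilde\rho_k=\langle1,\omega_k\rangle$. Then $\Phi_g'$ has slope $\tilde\rho_k$ on $(s_{k-1},s_k)$.

Introduce the inner product $(w,\bar w)=\langle w,\mathcal L^{-1/2}\bar w\rangle$. By (4.3), $(\omega_k,w)=\langle1,w\rangle$ for $w\in V_k$. Hence $(\omega_j,\omega_k)=\tilde\rho_{\min(j,k)}$. The $\omega_k$ form a basis, so $0<\tilde\rho_1<\dots<\tilde\rho_n$. Thus $\Phi_g'$ defines a polygon $\tilde g$ with nodes $\tilde a_j=s_{j-1}$. We mark its associated objects with tildes.

The linear map $\mathcal J:\omega_k\mapsto1_{\{1,\dots,k\}}$ is an isometry from $(\cdot,\cdot)$ to the inner product of $\tilde g$. It sends $e$ to $\tilde e$, and $y^{(k)}$ to $(s_k-\tilde a)_+$. We also have
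$$(\mathcal Ly^{(k)},\omega_j)=\tilde\rho_j1_{j\le k}.$$
For $j\le k$ this follows from (4.3). For $j>k$ we have $\mathcal Ly^{(k)}\in V_j$, so the left side equals $\langle1,\mathcal Ly^{(k)}\rangle=\rho_n(\nabla y^{(k)})_n=0$.

By the definition of $\tilde{\mathcal L}$, the inner product of $\tilde{\mathcal L}(s_k-\tilde a)_+$ with $1_{\{1,\dots,j\}}$ is also $\tilde\rho_j1_{j\le k}$. Hence $\mathcal J\mathcal L=\tilde{\mathcal L}\mathcal J$. For every function $\phi$, therefore,
$$\int\phi\,d\sigma_{\tilde g}=(e,\phi(\mathcal L)e)=\int\lambda^{-1/2}\phi\,d\sigma_g .\qquad∎$$

## 5. Identification of the cost

Let $\ell$ be as in Proposition 3.1. Applying that proposition to the narrow wedge and comparing with (1.1) gives
$$\Phi_\ell=\Phi_\theta,\qquad\text{where }\Phi_0(s)=\frac{s^3}6,\quad\Phi_\infty(s)=\frac{4\sqrt2}{15\pi}s^{5/2}.\tag{5.1}$$
We show that this forces $\ell=\ell_\theta$.

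The flat competitor $-st(1-|x|/\sqrt s)_+$ gives $\Phi_\ell(s)\le\sqrt s\,\ell(3s/2)$. Consequently
$$\ell'(a+)\ge\ell(a)/a\ge c\min(a^{3/2},a),\qquad a>0.\tag{5.2}$$

### 5.1 Strings

We use the language of Krein strings; see [DM] for background. Let $g\in\mathcal G$ be positive on $(0,\infty)$, and let $\rho$ be its right derivative. Define $\varphi_\lambda$ and $Y_\lambda$ by
$$\varphi_\lambda(a)=1-\lambda\int_0^a\frac{Y_\lambda(b)}{\rho(b)}\,db,\qquad Y_\lambda(a)=\int_{[0,a]}\varphi_\lambda\,d\rho .\tag{5.3}$$
Picard iteration gives a unique solution, entire in $\lambda$. It satisfies $|\varphi_\lambda(a)|\le\varphi_{-|\lambda|}(a)\le e^{|\lambda|a}$ and $\varphi_\lambda(a)=1-\lambda a+O(\lambda^2)$.

For compactly supported $\phi\in L^2(d\rho)$, put $\mathcal F\phi(\lambda)=\int\phi\varphi_\lambda\,d\rho$. Call a measure $\sigma$ on $[0,\infty)$ **spectral** for $g$ if $\mathcal F$ is an isometry into $L^2(\sigma)$.

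For a polygon, the eigenvectors of $\mathcal L$ are the vectors $(\varphi_\lambda(a_j))_j$ at the eigenvalues $\lambda$. So $\sigma_g$ has this isometry property.

**Lemma 5.1.** Suppose polygons $g_q$ converge pointwise to such a $g$. Then the measures $\sigma_{g_q}$ are locally bounded, and each of their vague limit points is spectral for $g$.

*Proof.* The measures $d\rho_q$ converge vaguely to $d\rho$. By Arzelà–Ascoli and uniqueness in (5.3), the solutions converge locally uniformly in $(a,\lambda)$. So for $\phi\in C_c^1[0,\infty)$ we have $\mathcal F_q\phi\to\mathcal F\phi$ locally uniformly. Moreover
$$\int|\mathcal F_q\phi|^2d\sigma_{g_q}\to\int|\phi|^2d\rho,\qquad\int\lambda|\mathcal F_q\phi|^2d\sigma_{g_q}\le\int\rho_q|\phi'|^2da\le C .$$
Taking $\phi\ge0$ concentrated near $0$ makes $\mathcal F\phi$ nonzero on any given compact set, which gives local boundedness. The second estimate gives tightness, so the isometry passes to the limit. It extends to all $\phi$ by density. ∎

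Define
$$\varpi_0(k)=k^2,\qquad\varpi_1(k)=\frac{k^2}{1-e^{-|k|}},\qquad\varpi_\infty(k)=|k| .$$

**Lemma 5.2.** In the variable $k=\sqrt\lambda$, the unique spectral measure of $g=\Phi_\theta'$ is $2k^{-1}\varpi_\theta(k)\,dk$.

*Proof.* Use $\rho=\Phi_\theta''(a)$ as the variable. For $\theta=0,1,\infty$ respectively,
$$a=\rho,\qquad a=\rho+\tfrac{\pi^2}2\rho^2,\qquad a=\tfrac{\pi^2}2\rho^2 .$$
Equation (5.3) is the eigenvalue equation of $-\partial_\rho P\partial_\rho$ on $L^2(0,\infty)$, with $P=\rho/a'(\rho)$ and boundary condition $P\varphi'=0$ at $0$.

Infinity is in the limit-point case, because constants are not in $L^2$. So the functions of bounded support in the domain form a core. Any isometry $\mathcal F$ therefore intertwines the resolvent with multiplication by $(\lambda-z)^{-1}$. This determines $|\mathcal F\phi|^2d\sigma$ for every $\phi$ and proves uniqueness. There is no atom at $0$, since $0$ is not an eigenvalue.

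For $\theta=0$ we have $\varphi=J_0(2k\sqrt\rho)$, and the Hankel transform gives $2k\,dk$. For $\theta=\infty$ we have $\varphi=\cos(\pi k\rho)$, which gives $2\,dk$.

For $\theta=1$ we have $\varphi=\partial_\rho Y$, where
$$Y''+k^2\Big(\pi^2+\frac1\rho\Big)Y=0,\qquad Y(0)=0,\quad Y'(0)=1 .$$
This is the Coulomb wave equation in the variable $\pi k\rho$, with zero angular momentum and Sommerfeld parameter $-k/2\pi$. By [DLMF, §33.2], as $\rho\to\infty$ and locally uniformly in $k>0$,
$$\varphi=C_k^{-1}\cos\Big(\pi k\rho+\frac k{2\pi}\log\rho+c_k\Big)+o(1),\qquad C_k^2=\frac k{1-e^{-k}} .$$
Truncate the problem at $\rho=\bar\rho$. By Sturm's oscillation theorem there are $(k+o(1))\bar\rho$ eigenvalues below $k^2$. An eigenfunction $\varphi_{k^2}$ has squared norm $(1+o(1))\bar\rho/(2C_k^2)$. Letting $\bar\rho\to\infty$ gives the spectral measure $2C_k^2\,dk$. ∎

Let $g_q\ge\ell$ be the polygon interpolating $\ell$ at the points of $2^{-q}\mathbb Z\cap[0,q]$. By §3.1, competitors may be taken with $(Du)_+$ bounded and compactly supported. Hence $\Phi_{g_q}\to\Phi_\ell=\Phi_\theta$. By convexity the derivatives converge too, so $\tilde g_q\to\Phi_\theta'$.

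Lemmas 5.1 and 5.2 give $\sigma_{\tilde g_q}\to2k^{-1}\varpi_\theta(k)\,dk$ vaguely. Proposition 4.2 and Lemma 5.1 then show that
$$\sigma=2\varpi_\theta(k)\,dk\quad\text{is spectral for }\ell.\tag{5.4}$$

### 5.2 The inverse problem

We use de Branges' ordering theorem [dB, Theorem 35] in the following form. Let two de Branges spaces be isometrically contained in the same $L^2(\sigma)$. If their defining functions have no real zeros and have order less than one (so are of bounded type in the upper half-plane), then one space contains the other.

*The first family of spaces.* Let $\rho,\varphi,Y$ now belong to $\ell$. For $a>0$ put $\mathcal H_a=\mathcal FL^2([0,a],d\rho)\subset L^2(\sigma)$. By (5.3), its reproducing kernel is
$$\int_{[0,a]}\varphi_\lambda\varphi_{\bar\mu}\,d\rho=\frac{\lambda Y_\lambda(a)\varphi_{\bar\mu}(a)-\bar\mu Y_{\bar\mu}(a)\varphi_\lambda(a)}{\lambda-\bar\mu}.$$
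So $\mathcal H_a$ is the de Branges space of $E(\lambda)=\varphi_\lambda(a)-i\lambda Y_\lambda(a)$. The kernel is positive on the real diagonal, so $E$ has no real zeros. The kernel at $0$ is $Y_\lambda(a)$, and its squared norm is $\rho(a)$.

To bound the order, let $z=|\lambda|$ be large and put $\Sigma=\varphi_{-z}+\sqrt z\,Y_{-z}$. Then $d\Sigma(b)\le\sqrt z\,\Sigma(b-)\,(db/\rho+d\rho)$. Use $\varphi_{-z}(b)\le e^{zb}$ for $b\le z^{-1/3}$, and Gronwall's inequality with (5.2) on $[z^{-1/3},a]$. This gives $\log\Sigma(a)=O(z^{2/3})$. So $E$ has order at most $2/3$.

*The second family of spaces.* Let $\mathcal P_B$ consist of the entire $F\in L^2(\sigma)$ for which $F(k^2)$ has exponential type at most $B$. By the Paley–Wiener theorem,
$$F(k^2)=\hat\phi(k)=\int_{-B}^B\phi(w)e^{ikw}dw\quad\text{with }\phi\text{ even},\qquad\|F\|^2=\int_{\mathbb R}\varpi_\theta|\hat\phi|^2dk .$$
Since $|\hat\phi|^2\le2B\|\phi\|_2^2$, this norm dominates a multiple of $\|\phi\|_2$. So $\mathcal P_B$ is complete and has continuous point evaluations.

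The space is isometrically invariant under conjugation, and under replacing a nonreal zero by its conjugate. It is therefore a de Branges space [dB, Theorem 23]. Its elements have order at most $\frac12$ and no common zero.

Its kernel at $0$ is $\hat\chi_B(\sqrt\lambda)$, where $\chi_B$ is supported in $[-B,B]$, has finite norm, and solves
$$2\pi\,\varpi_\theta(-i\partial_w)\chi_B=1\quad\text{on }(-B,B).\tag{5.5}$$
For $\theta=1$ this is (1.2). The squared norm of this kernel is
$$r_B=\int\chi_B=\sup_{F\in\mathcal P_B}|F(0)|^2/\|F\|^2 .$$
For $c\ge1$ we have $c^{-2}\varpi_\theta(k)\le\varpi_\theta(k/c)\le c^{-1}\varpi_\theta(k)$. Dilation therefore gives $c^2r_B\le r_{cB}\le c^3r_B$. So $B\mapsto r_B$ is an increasing bijection of $(0,\infty)$.

*Comparison.* By the ordering theorem, $\mathcal H_a\subset\mathcal P_B$ if $\rho(a)<r_B$, and $\mathcal P_B\subset\mathcal H_a$ if $\rho(a)>r_B$.

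Suppose $\rho$ jumps at some $a\ge0$, and choose $B$ with $\rho(a-)<r_B<\rho(a)$. Then $\mathcal P_B$ lies strictly between $\mathcal FL^2([0,a))$ and $\mathcal FL^2([0,a])$. These differ by one dimension, which is impossible. So $\rho$ is continuous, and by (5.2) it maps $(0,\infty)$ onto itself.

If $\rho(a')=r_B$, one of $\mathcal H_{a'}$ and $\mathcal P_B$ contains the other, and their kernels at $0$ have equal norms. The kernel of the smaller space is the projection of the other kernel, so they coincide:
$$\hat\chi_B(\sqrt\lambda)=\int_{[0,a']}\varphi_\lambda\,d\rho .$$
Comparing the first two Taylor coefficients gives, for every $a$,
$$\int_{-B}^B\Big(a-\frac{w^2}2\Big)\chi_B(w)\,dw=\int_{[0,a']}(a-b)\,d\rho(b).$$
The supremum of the right side over $a'>0$ is $\ell(a)$. Hence
$$\ell(a)=\sup_{B>0}\int_{-B}^B\Big(a-\frac{w^2}2\Big)\chi_B(w)\,dw .$$

For $\theta=1$ this is the definition of $\ell_1$. In the other two cases (5.5) is solved explicitly:

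- For $\theta=0$, $\chi_B=(B^2-w^2)/4\pi$, so $\ell(a)=\sup_B\big(\frac{aB^3}{3\pi}-\frac{B^5}{30\pi}\big)=\ell_0(a)$.
- For $\theta=\infty$, $\chi_B=\sqrt{B^2-w^2}/2\pi$, so $\ell(a)=\sup_B\big(\frac{aB^2}4-\frac{B^4}{32}\big)=\ell_\infty(a)$.

Thus $\ell=\ell_\theta$ for every ultrafilter, and Theorem 1 follows from Proposition 3.1. ∎

## 6. Proofs of the corollaries

**Corollary 2.** It suffices to consider sequences along which $H/T$ converges in $[0,\infty]$. If the limit is $c\in(0,\infty)$, use the height scale $H/c$ and the level $-c$. The flat case then follows from Theorem 1, Lemma 4.1 and (5.1).

Now let $\log Z(0,\cdot)=\mathcal B$ be a two-sided Brownian motion independent of the noise. Outside an event of probability at most $4e^{-N^2/2}$, we have $Z(0,\cdot)\ge e^{-1}1_{[-N^{-2},N^{-2}]}$. These data have the narrow wedge profile. Monotonicity in the data gives the upper bound on the probability.

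For the lower bound put $f_K(x)=K^{-1}+|x|-K\min(|x|,K)$. The process $\mathcal B(X\cdot)/H$ has variance $X/H^2\to0$ per unit length. By the Cameron–Martin formula, it lies below $f_K$ everywhere with probability at least $e^{-C_KH^2/X}$.

Here $H^2/X=(H/T^{1/3})^{3/2}=o(N)$. If $K\to\infty$ slowly enough, this probability is $e^{-o(N)}$ and the data $e^{Hf_K(\cdot/X)}$ have the narrow wedge profile. Theorem 1 gives the matching lower bound. ∎

**Corollary 3.** We use Wu's theorem [Wu, Theorem 1.8]. For continuous rescaled initial data bounded above by $C(1+|y|)$, the field
$$2^{1/3}T^{-1/3}\big(\log Z(Tt,2^{1/3}T^{2/3}y)+Tt/24\big)$$
converges in law, locally uniformly, to the KPZ fixed point as $T\to\infty$.

Let $F_j(y)=\sup_{y'}(F(y')-j|y-y'|)$, which decreases to $F$. For fixed $s$, the fixed points started from $sF_j(\cdot/\sqrt s)$ decrease almost surely to $\mathfrak h$. This follows from the variational formula for the fixed point and the parabolic decay of the directed landscape.

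Given a sequence $s\to\infty$, choose first $j\ge s$ and then $T$ so large that the following hold. The rescaled KPZ heights at the given points are within Prokhorov distance $e^{-s^4}$ of those of $\mathfrak h$. Also $H:=2^{-1/3}T^{1/3}s$ satisfies $H\ge j$ and $H/T\to0$.

These KPZ data have profile $f(x)=F(x/\sqrt2)$, and $N=s^3/2$. Apply Theorem 1 with $\theta=0$ and levels $z_i\pm\varepsilon$, and let $\varepsilon\to0$. The substitution $x=\sqrt2\,y$ turns $Du$ into $\frac14U_y^2-U_t$ and gives the constant $\frac12\cdot\sqrt2\cdot\frac{4\sqrt6}{5\pi}=\frac{4\sqrt3}{5\pi}$. ∎

## References

- [AJRS] T. Alberts, C. Janjigian, F. Rassoul-Agha, T. Seppäläinen, *The Green's function of the parabolic Anderson model and the continuum directed polymer*, arXiv:2208.11255.
- [AKQ] T. Alberts, K. Khanin, J. Quastel, *The continuum directed random polymer*, J. Stat. Phys. 154 (2014).
- [CC] M. Cafasso, T. Claeys, *A Riemann–Hilbert approach to the lower tail of the KPZ equation*, Comm. Pure Appl. Math. 75 (2022).
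- [CCR] C. Charlier, T. Claeys, G. Ruzza, *Uniform tail asymptotics for Airy kernel determinant solutions to KdV and for the narrow wedge solution to KPZ*, J. Funct. Anal. 283 (2022).
- [CG1] I. Corwin, P. Ghosal, *Lower tail of the KPZ equation*, Duke Math. J. 169 (2020).
- [CG2] I. Corwin, P. Ghosal, *KPZ equation tails for general initial data*, Electron. J. Probab. 25 (2020).
- [dB] L. de Branges, *Hilbert Spaces of Entire Functions*, Prentice-Hall, 1968.
- [DL] B. Derrida, J. Lebowitz, *Exact large deviation function in the asymmetric exclusion process*, Phys. Rev. Lett. 80 (1998).
- [DLMF] *NIST Digital Library of Mathematical Functions*, Chapter 33.
- [DM] H. Dym, H. McKean, *Gaussian Processes, Function Theory, and the Inverse Spectral Problem*, Academic Press, 1976.
- [KK] I. Kolokolov, S. Korshunov, *Optimal fluctuation approach to a directed polymer in a random medium*, Phys. Rev. B 75 (2007).
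- [KL] A. Krajenbrink, P. Le Doussal, *Simple derivation of the $(-\lambda H)^{5/2}$ tail for the 1D KPZ equation*, J. Stat. Mech. (2018) 063210.
- [KMS] A. Kamenev, B. Meerson, P. Sasorov, *Short-time height distribution in the one-dimensional Kardar–Parisi–Zhang equation: starting from a parabola*, Phys. Rev. E 94 (2016).
- [LT] Y. Lin, L.-C. Tsai, *Short time large deviations of the KPZ equation*, Comm. Math. Phys. 386 (2021).
- [MKV] B. Meerson, E. Katzav, A. Vilenkin, *Large deviations of surface height in the Kardar–Parisi–Zhang equation*, Phys. Rev. Lett. 116 (2016).
- [OT] S. Olla, L.-C. Tsai, *Exceedingly large deviations of the totally asymmetric exclusion process*, Electron. J. Probab. 24 (2019).
- [Pu] F. Pu, *Spatial minimum of the stochastic heat equation with flat initial data*, arXiv:2612.01117.
- [QR] J. Quastel, C. A. Rodriguez, *Airy path integral representation for the Kadomtsev–Petviashvili equation*, arXiv:2611.31500.
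- [SM] N. Smith, B. Meerson, *Exact short-time height distribution for the flat Kardar–Parisi–Zhang interface*, Phys. Rev. E 97 (2018).
- [SMP] P. Sasorov, B. Meerson, S. Prolhac, *Large deviations of surface height in the 1+1-dimensional Kardar–Parisi–Zhang equation: exact long-time results for $\lambda H<0$*, J. Stat. Mech. (2017) 063203.
- [Ts] L.-C. Tsai, *Exact lower tail large deviations of the KPZ equation*, Duke Math. J. 171 (2022).
- [Wu] X. Wu, *The KPZ equation and the directed landscape*, arXiv:2301.00547.
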